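# Global water waves on a sloping beach

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two-dimensional irrotational gravity water waves on a plane beach, with a freely moving contact point and no surface tension. For every acute beach angle, we prove that small, localized, compatible data generate a unique global solution. The solution decays like $t^{-1/2}$ and undergoes modified scattering. The contact point and the contact angle return to rest at a rate arbitrarily close to $t^{-1}$.

## 1. Introduction

On a beach, the free surface of the water ends at a contact point which slides along the bottom, and the fluid domain has a corner whose angle changes with time. We ask whether a small disturbance of still water in such a domain exists forever, and what becomes of the shoreline.

Identify the plane with $\mathbb C$, set gravity equal to $1$, and fix $\omega\in(0,\frac\pi2)$. The bottom is the line $e^{-i\omega}\mathbb R$, and still water fills the wedge $\{-\omega<\arg z<0\}$. Let $\sigma\mapsto z(t,\sigma)$, $\sigma\ge0$, be a Lagrangian parametrization of the free surface $\Gamma_t$ of the fluid domain $\Omega_t$. The contact point is $z(t,0)$. With $u=\bar z_t$, the irrotational Euler equations are
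$$
\text{(WW)}\quad\begin{cases}\operatorname{Re}\big((\bar z_{tt}-i)z_\sigma\big)=0,\\ u\text{ extends holomorphically to }\Omega_t\text{ and decays at infinity},\\ e^{-i\omega}u\text{ is real on the bottom.}\end{cases}
$$

We first recall some previous results. Ming and Wang [MW1] studied the Dirichlet–Neumann (D-N) operator on corner domains as a first step towards the beach problem. De Poyferré [P] proved short-time a priori estimates, for angles below $\pi/3$ in two dimensions. Ming [M] obtained weighted estimates without gravity. With surface tension and a dissipative law at the contact point, local well-posedness is proved in [MW2, MW3]. Vertical walls and angled crests are treated in [ABZ, KW, CEG], and the linear problem in [LM]. Global estimates with moving contact points are known for dissipative models, such as the Stokes and Muskat problems [GT, BCG].

In an ocean without boundary, Wu [W] proved almost global existence. Global existence is due to Ionescu and Pusateri [IP] and to Alazard and Delort [AD]; see also [IT, AIT]. By reflection these results cover a vertical wall. To our knowledge, no long-time result was known for an oblique beach.

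Fix $0<\alpha<\min(\frac12,\frac\pi\omega-2)$ and define, on $\mathbb R_+$,
$$
Y_0=L^2\cap C^\alpha,\qquad Y_1=\{f\in L^2: f_\sigma\in Y_0\},\qquad Y_i^S=\{f\in Y_i:\sigma f_\sigma\in Y_i\}.
$$
A *solution* is a $z$ satisfying (WW) such that $w=z-\sigma$ is $C^\infty$ in time with values in $Y^S_1$, and $\operatorname{Re}z_\sigma$ has a positive lower bound locally in time. This class allows the singularities at the corner.

Data $(w_0,w_1)$ for $(w,w_t)$, with $w_0(0)$ on the bottom, are *compatible* if (WW) has a formal solution $\sum w_jt^j/j!$ with all $w_j\in Y_1^S$. This condition is necessary for the existence of a solution.

**Theorem 1.1.** *Let $\omega\in(0,\frac\pi2)$ and $\kappa>0$. There exist $N,\varepsilon_0,C$ such that, for compatible data with*
$$
\varepsilon:=\sum_{j\le N}\|w_j\|_{Y_1^S}+\|u\|_{L^2(\Omega_0)}+\|z\partial_zu\|_{L^2(\Omega_0)}\le\varepsilon_0,
$$
*(WW) has a unique solution for all $t\in\mathbb R$. The free surface is a graph $y=\eta(t,x)$, and*
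$$
\|u\|_{W^{1,\infty}(\Omega_t)}+\|\eta_x\|_{W^{1,\infty}}\le C\varepsilon\langle t\rangle^{-1/2}.
$$
*The contact point and the contact angle $\omega(t)$ satisfy*
$$
|z(t,0)|+|z_t(t,0)|+|\omega(t)-\omega|\le C\varepsilon\langle t\rangle^{-1+\kappa}.
$$

**Theorem 1.2.** *For these solutions there is a function $\gamma_\infty$ on $(0,\infty)$ such that, at the surface point with abscissa $x=vt$,*
$$
u=\frac{\gamma_\infty(v)}{\sqrt{vt}}\exp\Big(\frac{it}{4v}+\frac{i|\gamma_\infty(v)|^2}{16v^4}\log t\Big)+O(\varepsilon t^{-3/4+\kappa})
$$
*as $t\to+\infty$, locally uniformly in $v>0$.*

Waves raised from rest are automatically compatible.

**Corollary 1.3.** *Let $p\in C_c^\infty((0,1)\times\mathbb R)$, and apply the surface pressure $\lambda p(t,x)$ to still water. If $|\lambda|$ is small, the motion exists for all time, and its state at $t=1$ satisfies the hypotheses of Theorem 1.1.*

The proof borrows several ideas. Differentiating only in time at a corner is the method of [P, MW2]. The Cauchy-integral commutators, and the use of scaling to detect null forms, come from [W]. The linearized equation is that of [BHL]. Estimating the scaling derivative through this equation, and testing along rays, follow [IT].

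The beach destroys translation invariance, so the usual normal forms are not available near the shore. We use one exact quasilinear energy on the whole surface. Offshore, its cubic terms are removed by integration by parts, in the spirit of [S], with no loss of derivatives. The remaining errors are concentrated at the shore. Scaling alone bounds them by $t^{-1+C\varepsilon}$, which is not integrable. A local smoothing estimate of Kato's type [K] supplies the missing decay.

**Organization of this paper.** Section 3 contains the elliptic estimates and Section 4 the local theory. Section 5 proves the energy estimates and Section 6 the decay estimates. The main results are proved in Section 7. Two known results are stated in the Appendix.

## 2. Notations

- $\|\cdot\|_p$ is the $L^p(\mathbb R_+)$ norm, $\|\cdot\|=\|\cdot\|_2$, and $(\cdot,\cdot)$ is the $L^2$ product.
- We write $z=x+iy$, $u_j=\partial_t^ju$ and $D=z_\sigma^{-1}\partial_\sigma$.
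- The first equation of (WW) says that $z_{tt}+i=iaz_\sigma$, with $a=(1+y_{tt})/x_\sigma$. We set $q=a_t/a$ and $q_j=\partial_t^jq$. Then
$$u_2+iau_\sigma=q(u_1-i).\tag{2.1}$$
- The equations, and the objects $u_j$, $q$, $D$, $a\partial_\sigma$, $d\sigma/a$, are invariant under relabeling of $\sigma$. The *graph coordinate* is $X=x(t,\sigma)-x(t,0)$.
- A function is of *class $n$* when it is extended to $\mathbb R$ by $f(-\sigma)=e^{2in\omega}\overline{f(\sigma)}$. Extending $z$ in class $-1$ reflects the fluid across the bottom. The function $u$ has class $1$, and $D$ raises the class by one.
- $Pf=\frac12f+\frac1{2\pi i}\,\mathrm{p.v.}\int_{\mathbb R}\frac{f(\sigma')z_\sigma(\sigma')}{z(\sigma)-z(\sigma')}d\sigma'$ is the Cauchy projection of the doubled domain. It preserves classes and commutes with $D$.
- $\mathcal H_n$ consists of the functions of class $n$ with $Pf=f$. The last two conditions of (WW) mean that $u\in\mathcal H_1$.
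- The *flat* case is $z=\sigma$. The seminorm $\|f\|_{\dot H^{1/2}}$ is the Dirichlet norm of the harmonic extension of $f$ to the flat wedge, with Neumann condition on the bottom.
- $X_0=\cot\frac\omega2$, and $\chi(X)$ is a smooth cut-off equal to $0$ for $X\le X_0$ and to $1$ for $X\ge2X_0$.

## 3. Elliptic estimates on the corner domain

In the flat case, the Mellin transform shows that $F\in\mathcal H_n$ satisfies
$$\operatorname{Im}F=\mathcal T_n\operatorname{Re}F,\qquad \mathcal T_n=\tan\big(\omega(\sigma\partial_\sigma+n)\big).$$
The conformal map $\zeta^{\pi/\omega}$ gives
$$F(\zeta)=\frac1\omega\int_0^\infty\Big(\frac\sigma\zeta\Big)^n\frac{\zeta^{\pi/\omega}\operatorname{Im}F(\sigma)}{\zeta^{\pi/\omega}-\sigma^{\pi/\omega}}\frac{d\sigma}\sigma\quad(n=1,2),\tag{3.1}$$
$$F(\zeta)=\frac1{i\omega}\int_0^\infty\Big(\frac\sigma\zeta\Big)^n\frac{(\zeta\sigma)^{\pi/2\omega}\operatorname{Re}F(\sigma)}{\zeta^{\pi/\omega}-\sigma^{\pi/\omega}}\frac{d\sigma}\sigma\quad(n=0,1).\tag{3.2}$$

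**Lemma 3.1.** *Let $2\le p<\infty$, and let $z_\sigma$ and $c$ be close to $1$ in $L^\infty(\mathbb R_+)$. The following maps are isomorphisms onto the real-valued functions in the stated space. Their inverses depend analytically on $(z_\sigma,c)$.*

1. *In $L^p$: $F\mapsto\operatorname{Im}(cF)$ on $\mathcal H_1,\mathcal H_2$, and $F\mapsto\operatorname{Re}(cF)$ on $\mathcal H_0,\mathcal H_1$.*
2. *In $H^1$: $\operatorname{Im}$ on $\mathcal H_1$, and $\operatorname{Re}$ on $\mathcal H_0$.*
3. *In $Y_0$, when $c-1$ is small in $Y_0$: $F\mapsto\operatorname{Im}(cF)$ on $\mathcal H_1,\mathcal H_2$.*

*Proof.* Consider first the flat case with $c=1$. Since $\omega<\pi/2$, the relevant symbols $\cot\omega(\lambda+n)$ and $\tan\omega(\lambda+n)$ have no poles for $-\frac12\le\operatorname{Re}\lambda<0$. In (2) they have none for $|\operatorname{Re}\lambda|\le\frac12$. Mikhlin's theorem gives (1) and (2).

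The operator (3.1) maps $1$ to $e^{in\omega}/\sin n\omega$. It preserves the bound $O(\sigma^\alpha)$, because $n+\alpha<\pi/\omega$. Privalov's theorem on dyadic intervals then gives (3), with $F$ continuous across $\sigma=0$.

In general, $P$ is bounded on $L^p(\mathbb R)$, $H^1(\mathbb R)$ and $L^2\cap C^\alpha(\mathbb R)$, and is analytic in $z_\sigma$ (Theorem A.1). Hence it maps the flat space $\mathcal H_n$ isomorphically onto the perturbed one. Composed with this isomorphism, each map is a small perturbation of the flat map. ∎

Apply (2) to $u$ and (3) to $Du$. The condition $u\in\mathcal H_1$ becomes $x_t=\mathcal Ky_t$, where $\mathcal K$ is bounded on $Y_1$ and analytic in $z_\sigma-1\in Y_0$.

Define $\mathcal T$ by $\operatorname{Im}(z_\sigma F)=\mathcal T\operatorname{Re}(z_\sigma F)$ for $F\in\mathcal H_1$. It is invertible on $L^2$, and $\mathcal T^{-1}$ is bounded on $Y_0$. The scaled D-N operator is
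$$\Lambda=|z_\sigma|\partial_n=-\mathcal T\partial_\sigma,$$
with flat value $\Lambda_0=-\mathcal T_1\partial_\sigma$. It is nonnegative and self-adjoint with domain $H^1$, by [JK] applied to the doubled domain. It is analytic in $z_\sigma\in L^\infty$ as an operator $\dot H^1\to L^2$. It is also analytic as a form on $\dot H^{1/2}$, as one sees by pulling back the Dirichlet integral with $\sigma+se^{-i\omega}\mapsto z(\sigma)+se^{-i\omega}$.

For $F$ of class $1$, let $\mathcal NF=\operatorname{Im}(z_\sigma F)-\mathcal T\operatorname{Re}(z_\sigma F)$, so that $\mathcal NP=0$. If $\Phi\in\mathcal H_0$ has real part $\varphi$, Cauchy's theorem gives
$$(\varphi,\mathcal NF)=\operatorname{Im}\int_0^\infty\Phi Fz_\sigma\,d\sigma.\tag{3.3}$$
A variation $\delta z=\xi$ gives $\delta P=[\xi,P]D$. Consequently, for a varying $F\in\mathcal H_n$,
$$\delta F-\xi DF\in\mathcal H_n.\tag{3.4}$$
Applying this to the extension $\Theta$ of $\theta$ yields the shape derivative
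$$(\delta\Lambda\,\theta,\varphi)=\operatorname{Im}\int_0^\infty\xi\,\Theta_\sigma\Phi_\sigma z_\sigma^{-1}d\sigma.\tag{3.5}$$

The shore enters through $\Sigma=\mathcal T_0+\mathcal T_1^{-1}$, whose analogue on the whole line is zero.

**Lemma 3.2.** *One has $\|\sigma\partial_\sigma\Sigma f\|\lesssim\|f\|$. The function $\rho=\Sigma\mathcal T_1f_\sigma$ extends holomorphically to $|\arg\zeta|<\omega$, and*
$$\|\sigma^{1/2}\rho\|+\sup_{0\le s\le1}\|X^{1/2}\rho(X-is)\|_{L^2(X\ge X_0)}\lesssim\|f\|_{\dot H^{1/2}}.$$

*Proof.* The symbol of $\Sigma$ is $\cos\omega/(\cos\omega\lambda\,\sin\omega(\lambda+1))$. It decays exponentially on $\operatorname{Re}\lambda=-\frac12$, which gives the first bound.

If $f=\int\hat f(\xi)\sigma^{i\xi}d\xi$, then $\|f\|^2_{\dot H^{1/2}}\simeq\int\xi\tanh(\omega\xi)|\hat f|^2d\xi$, and
$$\rho(\zeta)=\int\frac{i\xi\cos\omega}{\cos\omega(i\xi-1)\,\cosh\omega\xi}\,\hat f(\xi)\zeta^{i\xi-1}d\xi.$$
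Plancherel's theorem bounds $\|\sigma^{1/2}\rho\|$ and the $L^2$ norm of $\rho$ in the sector. The mean value inequality on discs of radius $\simeq X$ gives the last bound. ∎

## 4. Local well-posedness

**Proposition 4.1.** *For each $s$ there is $N(s)$ with the following property. If the data are compatible and $\sum_{j\le N(s)}\|w_j\|_{Y_1}$ is small, there is a unique solution on $[0,1]$. Its norm in $C^s([0,1];Y_1)$ tends to zero with this sum. The same holds after a horizontal translation of the bottom, and for zero data with a small pressure $\lambda p$.*

No smallness of $\sigma\partial_\sigma w_j$ is required.

*Proof.* Given $y$, determine $x$ from the ordinary differential equation $x_t=\mathcal Ky_t$. We must solve
$$\mathcal F(y):=\operatorname{Re}(\bar{\mathbf g}z_\sigma)=0\quad\text{in }Y_0,\qquad\mathbf g=z_{tt}+i+\lambda p_x(t,x).$$
Borel's lemma gives a small $y^{\rm app}$ for which $\mathcal F$ vanishes to infinite order at $t=0$. We seek a correction vanishing to infinite order there.

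*Step 1: linearization.* Write $\mathbf g=(c+ia)z_\sigma$, so that $c=\mathcal F/|z_\sigma|^2$. For a variation $\xi=\delta z$, put
$$W=\delta u-\xi Du\in\mathcal H_1,\qquad \theta=\operatorname{Re}(\bar{\mathbf g}\xi),\qquad m=\operatorname{Im}(\xi\bar z_\sigma).$$
Since $\mathcal F=\partial_t\operatorname{Re}(uz_\sigma)+\partial_\sigma(y-\frac12|u|^2+\lambda p)$, a direct computation gives
$$\delta\mathcal F=\partial_t\operatorname{Re}(Wz_\sigma)+\theta_\sigma,\qquad m_t=-\mathcal T\operatorname{Re}(Wz_\sigma),\qquad\theta=am+c\operatorname{Re}(\bar z_\sigma\xi).\tag{4.1}$$
Therefore
$$\delta\mathcal F=\mathcal L\theta+\partial_t\mathcal T^{-1}\partial_t\big(ca^{-1}\operatorname{Re}(\bar z_\sigma\xi)\big),\qquad\mathcal L\theta=\theta_\sigma-\partial_t\mathcal T^{-1}\partial_t(\theta/a).\tag{4.2}$$
The function $\theta$ determines $\xi$. Indeed, solve the definition of $\theta$ for $\operatorname{Im}\xi$ and substitute in the linearization of $x_t=\mathcal Ky_t$. As $\mathbf g-i$ is small, this gives a linear ordinary differential equation for $\operatorname{Re}\xi$ in $Y_1$.

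*Step 2: inversion of $\mathcal L$.* The equation $\mathcal L\theta=f$ reads
$$\partial_t^2(\theta/a)+\Lambda\theta=\mathcal T_t\mathcal T^{-1}\partial_t(\theta/a)-\mathcal Tf.$$
This is a wave equation for a smooth family of nonnegative forms, with bounded lower-order terms. Galerkin's method solves it with zero data.

After $l$ time differentiations, the commutator $(\partial_t^j\Lambda)\partial_t^{l-j}\theta$, $j\ge1$, is controlled by $\|\partial_t^{l-j}\theta_\sigma\|$. The equation $\mathcal L\theta=f$ bounds this by $f$ and by time derivatives of $\theta$ of order at most $l+1$. So the energy estimates close at every order. The same equation then gives $\theta_\sigma\in C^\infty_tY_0$, since $H^1\subset Y_0$. Interpolation in time makes all these estimates tame, with a fixed loss.

*Step 3: iteration.* All our operators are covariant under dilations of $\sigma$, so $\sigma\partial_\sigma$ obeys the Leibniz rule on them. The tame estimates therefore also hold for the norms $\|f\|_{Y_i}+c_0\|\sigma f_\sigma\|_{Y_i}$, uniformly in $c_0\in(0,1]$. Choose $c_0$ so that $w_0,\dots,w_{N(s)}$ are small in this norm. The last term of (4.2) is bilinear in $(\mathcal F,\xi)$, so Theorem A.2 gives a solution.

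*Step 4: uniqueness.* The equations express $\operatorname{Re}(z_\sigma u_j)$ and $(I-P)u_j$, $j\ge1$, through lower time derivatives. By Lemma 3.1, the data determine all $w_j$. So the difference $d$ of two solutions vanishes to infinite order at $t=0$. At a solution the inverse in Step 2 is exact. Hence, for some $l$ and uniformly in small $\tau$, the $C^j([0,\tau];Y_1)$ norms satisfy
$$\|d\|_{C^0}\lesssim\|d\|_{C^l}^2\lesssim\|d\|_{C^0}\|d\|_{C^{2l}}.$$
Thus $d=0$ for small $\tau$, and the argument can be continued. ∎

## 5. Energy estimates

### 5.1. The energies

The trace $\psi$ of the velocity potential satisfies $\psi_t=\frac12|u|^2-y\in H^1$, so the kinetic energy stays finite. The quantity
$$\int_{\Omega_t}|u|^2+\int_{\Gamma_t}y^2dx-\tfrac13\cot\omega\;y(t,0)^3$$
is conserved. Since $|y(t,0)|^3\lesssim\|y\|^2\|y_X\|_\infty$, we have, for small slope,
$$\|u\|_{L^2(\Omega_t)}+\|y\|_{L^2(dX)}\lesssim\varepsilon.\tag{5.1}$$

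Fix $J=N(2)+20$ and a large integer $k$. We use three unknowns $\theta\in\{r,r_t,\theta_k\}$, each satisfying an equation
$$\theta_{tt}+a\Lambda\theta=F.\tag{5.2}$$

The scaling $z\mapsto\lambda^{-2}z(\lambda t,\lambda^2\sigma)$ preserves (WW). Its variation is $\xi=tz_t+2\sigma z_\sigma-2z$, for which
$$W=t(u_1-\bar uDu)+2zDu-u.$$
By (4.1) there is $r$ with $r_\sigma=\operatorname{Re}(Wz_\sigma)$ and $r_t=-\operatorname{Re}((u_1-i)\xi)$. It solves (5.2) with $F=qr_t$. Its derivative $r_t$ solves (5.2) with
$$F=-a\Lambda_tr-a_t\Lambda r+(qr_t)_t.\tag{5.3}$$

Finally let $\theta_k=\operatorname{Re}((z_{tt}+i)u_k)$. Differentiate $u_1-i=-ia\bar z_\sigma$ exactly $k+1$ times, multiply by $z_\sigma$, and take the real part. This gives $\operatorname{Re}(z_\sigma u_{k+2})+\partial_\sigma\theta_k=f$, where
$$f=\operatorname{Re}\Big(u_k\partial_\sigma\bar u_1-iz_\sigma\sum_{j=1}^k\tbinom{k+1}j\partial_t^ja\,\partial_\sigma u_{k-j}\Big).$$
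Applying $\mathcal T$, we find that $\theta_k$ solves (5.2) with
$$F=\operatorname{Re}(2\bar u_2u_{k+1}+\bar u_3u_k)-a\mathcal Tf-a\mathcal Nu_{k+2}.\tag{5.4}$$

Let $E[\theta]=(\theta_t,\theta_t/a)+(\Lambda\theta,\theta)$, and let $\mathcal E$ be the sum of the three energies. It does not depend on the labels, $\mathcal E(0)\lesssim\varepsilon^2$, and
$$E[\theta]'=2(F,\theta_t/a)-(q\theta_t,\theta_t/a)+(\Lambda_t\theta,\theta).\tag{5.5}$$

For $t\ge1$ we work on the window $I=[t-1,t]$, *relabeled so that $\sigma=X$ at time $t$*. Set
$$A=\sup_I\sum_{j\le J}\|u_j\|_{W^{1,\infty}},\qquad B=\sup_I\sum_{j\le J+2}\|u_j\|,$$
$$\nu=A^2+\sup_I\sum_{j\le J}\Big(\big\|\langle\sigma\rangle^{-1/2}(|u_j|+|\partial_\sigma u_j|)\big\|_\infty+\|q_j\|_\infty\Big),$$
$$m(\sigma)^2=\int_I\Big(\sum_{j\le k+1}|u_j|^2+\sum_{j\le k-1}|\partial_\sigma u_j|^2\Big)dt,\qquad M^2=\varepsilon^2+\|m\|^2+\int_I\mathcal E.$$
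On the window, $|z_\sigma-1|+|a-1|\lesssim A$. We also put $\varrho(\sigma)=\min(A,\nu\langle\sigma\rangle^{1/2})$.

**Proposition 5.1.** *If $A$ and $B$ are small on $[1,T]$, then*
$$M(T)^2\lesssim\varepsilon^2+\int_1^T\nu M^2\,dt.$$

### 5.2. Products and linear relations

Let $L=k-1$. We call $u_j$, $\partial_\sigma u_j$, $q_j$ and their conjugates *factors*, of *level* $(j-2)_+$, $j$, $j$ respectively. If $f$ has level at most $l\in[0,L]$, the Gagliardo–Nirenberg inequality in time gives
$$\|f(\cdot,\sigma)\|_{L^{2L/l}(I)}\lesssim\varrho(\sigma)^{1-l/L}m(\sigma)^{l/L}.\tag{5.6}$$
For $q_j$ we use here the formula $q=\partial_t\log((1+y_{tt})/x_\sigma)$.

Thus a product of at least two factors, of total level at most $L$, has $L^2(I)$ norm $\lesssim\varrho m$. Integrating (5.6) in $\sigma$ gives the same bound on $I\times\mathbb R_+$, with $A,M$ in place of $\varrho,m$. Errors written $O(AM)$, $O(A^2M)$ or $O(\nu M)$ are measured in $L^2(I\times\mathbb R_+)$.

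Differentiating $u=Pu$ gives
$$(I-P)u_l=\sum_{j=1}^l\tbinom lj[\bar u_{j-1},P]Du_{l-j}+\mathcal R_l.\tag{5.7}$$
Here $\mathcal R_l$ is a sum of terms $\widetilde{\mathcal C}(\partial_t^{j_1}z,\dots,\partial_t^{j_n}z;u_{j_0})$ from Theorem A.1, with $n\ge2$, $j_1,\dots,j_n\ge1$ and $\sum j_i=l$.

In each term, leave undifferentiated in $\sigma$ the argument which is the highest time derivative of $z$ or $\bar z$. For $l\le k+2$, the total level is then at most $L$ in the displayed sum. It is at most $L-1$ in $\mathcal R_l$, so there all exponents can be taken finite. The extreme term equals $(I-P)(\bar u_{l-1}Du)$. By (5.6) and Theorem A.1,
$$(I-P)u_l=O(AM),\qquad\mathcal R_l=O(A^2M)\qquad(l\le k+2),\tag{5.8}$$
$$\|\partial_\sigma(I-P)u_l\|_{L^{2L/l'}(I\times\mathbb R_+)}\lesssim A^{2-l'/L}M^{l'/L}\qquad(1\le l\le l'\le L).\tag{5.9}$$

**Lemma 5.2.** *Let $\Phi\in\mathcal H_0$ have real part $\partial_t\theta_k$. Then*
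$$\varrho\,q_j=O(\nu M)\quad(j\le L),\qquad\varrho\,(\Phi-iu_{k+1})=O(\nu M),\tag{5.10}$$
$$M^2\lesssim\varepsilon^2+\int_I\mathcal E,\qquad\int_I|\mathcal E'|\lesssim AM^2.\tag{5.11}$$

*Proof.* By (5.8), (5.9) and Lemma 3.1,
$$\operatorname{Re}u_j=\mathcal T_1^{-1}\operatorname{Im}u_j+O(AM)\qquad(j\le k+1),$$
and for $j\le L$ this may be differentiated in $\sigma$. Differentiating (2.1) gives $u_{j+2}+i\partial_\sigma u_j=-iq_j+O(AM)$ for $j\le L$. Taking real and imaginary parts, and using $\mathcal T_1\partial_\sigma=\partial_\sigma\mathcal T_0$, we get
$$\operatorname{Re}u_{j+2}=\partial_\sigma\operatorname{Im}u_j+O(AM),\qquad q_j=-\partial_\sigma\Sigma\operatorname{Im}u_j+O(AM).$$
Moreover $\partial_t\theta_k=-\operatorname{Im}u_{k+1}+O(AM)$. Hence
$$\Phi-iu_{k+1}=-i\Sigma\mathcal T_1\partial_\sigma\operatorname{Im}u_{k-1}+O(AM).$$
Lemma 3.2 now gives (5.10).

The same relations bound $\|m\|$ by $AM$ and the $L^2$ norms of $\partial_t^jy$, $j\le k+2$. Interpolating between (5.1) and $\partial_t\theta_k$ gives the first part of (5.11).

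In all three equations (5.2) we have $F=O(AM)$. For (5.3) this uses $\|r_\sigma\|\lesssim\|r_{tt}\|+A\|r_t\|$. So (5.5) gives the second part. ∎

**Lemma 5.3.** *Throughout the window,*
$$\|z_\sigma-1\|_{Y_0}+\sum_{j\le J-3}\|u_j\|_{Y_1}\lesssim B,\qquad\sum_{j\le k-4}\big(\|u_j\|_{Y_1}+\|q_j\|_{Y_0}\big)\lesssim M(1+M)^{C_k}.$$

*Proof.* The preceding relations, with $k$ replaced by $J+1$, give $\sup_I\|u_j\|_{H^1}\lesssim B$ for $j<J$. Also $\sup_I\|u_j\|_{H^1}\lesssim M$ for $j\le k-2$.

Use graph labels at the time considered, and the identities
$$y_\sigma=-\frac{x_{tt}}{1+y_{tt}}\,x_\sigma,\qquad x_t=\mathcal Ky_t.$$
The first shows that $z_\sigma-1$ is $O(B)$ in $Y_0$. Differentiate it $j$ times in $t$, and the second $j-1$ times. Since $x_{tt}$ is small in $Y_0$, this bounds $\|\partial_t^jz_\sigma\|_{Y_0}$ by a polynomial without constant term in the lower-order norms and in $\|u_l\|_{H^1}$, $l\le j+1$. Both estimates follow by induction. The first estimate also shows that the changes of labels within a window are bounded in $C^{1+\alpha}$. ∎

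### 5.3. Two normal form lemmas

Fix $0\le\vartheta_0\in C_c^\infty(0,1)$ of integral one, and let $\vartheta(t)=\int_1^T\vartheta_0(s-t)ds$. We call a function $R(t)$ *negligible*, and write $R\equiv0$, if
$$\Big|\int\vartheta R\,dt\Big|\lesssim(AM^2)(1)+(AM^2)(T)+\int_1^T\nu M^2dt.$$
By (5.11), Proposition 5.1 follows once we show $\mathcal E'\equiv0$.

Consider a product of at least three factors, of total level at most $2L$, integrated against $d\sigma/a$. Integration by parts in time reduces every level to at most $L$. Derivatives of $\vartheta$ live on the first and last windows and cost only $AM^2$. By (5.6), the reduced product has $L^1(I)$ norm $\lesssim\varrho m^2$. It is therefore negligible in each of these cases:

- it has four or more factors;
- it is supported in $X\le2X_0$;
- it contains a factor $q_j$.

In the last case we interpolate $q_j$ between $|q|\le\nu$ and $\|q\|_{H^L(I)}$. The bound becomes $\nu m^2+\varrho\|q\|_{H^L(I)}m$, and (5.10) applies. In the same way, a product of at least two factors which contains some $q_j$ and has total level at most $L$ is $O(\nu M)$.

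**Lemma 5.4.** *If $j+l+n=2k+4$ and $3\le j,l,n\le k+1$, then $\int\chi\,u_ju_l\bar u_n\,d\sigma/a\equiv0$.*

*Proof.* The operator $\mathcal Q=\partial_ta^{-1}\partial_t+i\partial_\sigma$ is formally self-adjoint for $dt\,d\sigma$, and
$$2a^{-1}f_tg_t=\mathcal Q(fg)-f\mathcal Qg-g\mathcal Qf.$$
Take $f=u_{j-1}$ and $g=u_{l-1}$. Multiply by $\vartheta\chi\bar u_n$, integrate, and move the first $\mathcal Q$ onto $\vartheta\chi u_n$. Terms with derivatives of $\vartheta\chi$ are negligible.

By (2.1), $\mathcal Qu=i\partial_ta^{-1}$. Hence $a\mathcal Qu_d$ is a sum of products of total level at most $d$, each containing a time derivative of $q$. All remaining terms thus contain such a factor and have total level at most $2L$. ∎

This lemma misses the terms in which the conjugated factor has the fewest derivatives. For them we move the contour into the water.

Regard an unknown $\theta$ as a function of $(t,X)$, and denote its material derivative by $\dot\theta$. Define functions holomorphic in the flat wedge by
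$$\Theta=(1+i\mathcal T_0)\theta,\qquad g=\Theta_X,\qquad h=(1+i\mathcal T_0)\dot\theta.$$
Let $v_j=\chi u_j$.

**Lemma 5.5.** *For $j\le2$ one has $\int\bar v_jg^2dX\equiv0$. If $\theta$ is $r_t$ or $\theta_k$, then also $\int\bar v_jgh\,dX\equiv\int\bar v_jh^2dX\equiv0$.*

*Proof.* *Step 1: the equations below the surface.* The material derivative is $\partial_t+b\partial_X$, where $b(0)=0$ and $\|b\|_{W^{1,\infty}}\lesssim A$. In graph labels $a=1+y_{tt}$. By (2.1), for $j\le J-2$,
$$|v_j|\lesssim\varrho,\qquad\partial_tv_j=v_{j+1}+O_{L^\infty}(\nu),\qquad\partial_Xv_j=iv_{j+2}+O_{L^\infty}(\nu).\tag{5.12}$$
Equation (5.2) becomes
$$\partial_t\theta=\dot\theta-b\theta_X,\qquad\partial_t\dot\theta=-\Lambda_0\theta-b\dot\theta_X-(a\Lambda-\Lambda_0)\theta+F.\tag{5.13}$$

Let $\mathcal P_s$ be the operator (3.2), with $n=0$, evaluated at $\zeta=X-is$ for $X\ge X_0$ and $0<s\le1$. For $\varphi=\mathcal P_s^*f$ we have
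$$\|\varphi\|_{H^{1/2}}+\|\min(X,1)\varphi_X\|\lesssim s^{-1}\|f\|.$$
Away from the origin this is Schur's test. Near the origin, $\varphi$ is $X^{\pi/2\omega-1}$ times an analytic function of $X^{\pi/\omega}$, and $\pi/2\omega>1$.

By duality, $\mathcal P_s$ maps each error term of (5.13) to $O(s^{-1}AM)$. A further derivative $\partial_X$ costs $s^{-1}$. Also
$$-(1+i\mathcal T_0)\Lambda_0\theta=-ig+i\Sigma\mathcal T_1\theta_X.$$
By Lemma 3.2, at depth $s$ we therefore have
$$\Theta_t=h+e_1,\qquad h_t=-ig+e_2,\tag{5.14}$$
where $\varrho e_1$, $\varrho e_2$ and $s\varrho\,\partial_Xe_1$ are $O(s^{-1}\nu M)$. Moreover $\|h\|+s\|g\|\lesssim M$, and $\|\Theta\|\lesssim M$ unless $\theta=r$.

*Step 2: the algebra.* Write $[j;Z]=\int\bar v_j(X)Z(X-is)dX$. By (5.12) and (5.14), up to errors of size $s^{-2}\nu M^2$ in $L^1(I)$,
$$\begin{aligned}
\tfrac d{dt}[j;h^2]&=[j+1;h^2]-2i[j;gh],\\
\tfrac d{dt}[j;gh]&=[j+1;gh]+\tfrac i2[j+2;h^2]-i[j;g^2],\\
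\tfrac d{dt}[j;\Theta^2]&=[j+1;\Theta^2]+2[j;\Theta h],\\
\tfrac d{dt}[j;\Theta h]&=[j+1;\Theta h]+[j;h^2]+\tfrac12[j+2;\Theta^2].
\end{aligned}$$
The last two lines are used only when $\theta\neq r$. With the same errors,
$$-i[j;g^2]=\tfrac d{dt}\big([j;gh]-\tfrac i2[j+1;h^2]\big),\qquad[j;h^2]=\tfrac d{dt}\big([j;\Theta h]-\tfrac12[j+1;\Theta^2]\big).$$
The first line then treats $[j;gh]$. So all three forms are negligible at depth $s$, with constant $s^{-2}$.

*Step 3: return to the surface.* Let $Z$ be $g^2$, $gh$ or $h^2$. Let $c(s)$ equal $1$ near $0$ and $0$ near $1$, and put
$$\zeta(X,s)=c(s)\sum_{l\le3}\frac{(-s)^l}{l!}\bar v_{j+2l}(X).$$
By (5.12), $(\partial_s+i\partial_X)\zeta=\sum_{l\le4}c_l(s)\bar v_{j+2l}+O_{L^\infty}(\nu)$, with $c_l=O(s^3)$. Since $Z$ is holomorphic,
$$\int\bar v_jZ\,dX=-\int_0^1\!\!\int(\partial_s+i\partial_X)\zeta\;Z(X-is)\,dX\,ds.$$
The error term is negligible because $\iint|Z|\lesssim M^2$. Step 2 handles the rest. ∎

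### 5.4. Proof of Proposition 5.1

The term with $q$ in (5.5) is negligible.

In $(\Lambda_t\theta,\theta)$, split the variation as $z_t=(1-\chi)\bar u+\bar v_0$. The first part has Lipschitz constant $O(\nu)$. In the second part, analyticity lets us replace the surface by the flat one, with error $O(A^2E[\theta])$. By (3.5), what remains is $\operatorname{Im}\int\bar v_0g^2\equiv0$.

It remains to treat $(F,\theta_t/a)$. For $\theta=r$ this is immediate.

*The unknown $r_t$.* In (5.3) only $(\Lambda_tr,r_{tt})$ matters. The same reduction turns it into $\operatorname{Im}\int\bar v_0g_0h_X$, with $g_0=(1+i\mathcal T_1)r_X$. This form is bounded by $A\|g_0\|\|h\|$. The equation for $r$ gives
$$g_0=ih+\Sigma\mathcal T_1r_X+O(AM).$$
The middle term is negligible, by one integration by parts and both estimates of Lemma 3.2. By (5.12), the first term gives a multiple of $\int\bar v_2h^2\equiv0$.

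*The unknown $\theta_k$.* The sum in the definition of $f$ is $O(\nu M)$. By (3.3), (5.4), (5.7) and (5.8),
$$(F,\theta_t/a)\equiv\int\theta_t\operatorname{Re}(2\bar u_2u_{k+1}+\bar u_3u_k)\frac{d\sigma}a+\int\operatorname{Im}\Phi\,\operatorname{Re}(u_k\partial_\sigma\bar u_1)\,d\sigma-\sum_{j=1}^{k+2}\tbinom{k+2}jS_j,$$
where
$$S_j=\big(\theta_t,\mathcal N[\bar u_{j-1},P]Du_{k+2-j}\big)=\operatorname{Im}\int\Phi\,\bar u_{j-1}\,\partial_\sigma Pu_{k+2-j}\,d\sigma.$$

In the first two integrals and in $S_j$, $j\ge3$, the following changes are negligible. We drop $P$, by (5.9). We replace $\Phi$ by $iu_{k+1}$, by (5.10). We replace $a\partial_\sigma u_l$ by $iu_{l+2}$, by (2.1). We insert $\chi$. Thus
$$S_j\equiv-\operatorname{Im}\int\chi\,u_{k+1}u_{k+4-j}\bar u_{j-1}\frac{d\sigma}a\qquad(j\ge3).$$
Lemma 5.4 now disposes of the second integral, of the term with $\bar u_3$, and of $S_j$ for $4\le j\le k+1$. Next,
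$$2\operatorname{Re}(iu_{k+1})\operatorname{Re}(\bar u_2u_{k+1})=\operatorname{Re}(i\bar u_2u_{k+1}^2)-|u_{k+1}|^2\operatorname{Im}u_2.$$
*The last term cancels against $-S_{k+2}$.* The other term and $S_3$ reduce to $\int\bar v_2h^2\equiv0$, by (5.10) and $\Phi=h+O(AM)$.

Finally let $j=1,2$. The operator $[\zeta,P]D$ has $L^2$ norm $\lesssim\|\zeta_\sigma\|_\infty$. As above, we may therefore replace $\bar u_{j-1}$ by $\bar v_{j-1}$ and the surface by the flat one. Up to $O(AM)$, the functions $u_{k+1}$ and $u_k$ equal $-ih-\Sigma\dot\theta$ and $-i\Theta-\Sigma\theta$, which belong to the flat space $\mathcal H_1$. Lemma 3.2 removes the terms with $\partial_X\Sigma$. Hence
$$S_1\equiv\tfrac12\operatorname{Im}\int\bar v_2h^2\,dX,\qquad S_2\equiv-\operatorname{Re}\int\bar v_1gh\,dX.$$
Both are negligible by Lemma 5.5. ∎

## 6. Decay estimates

We choose, in this order, a small $\delta$, an integer $k\ge(J+3)/\delta+4$, the exponent $p=2+1/(\alpha\delta)$, and $\beta=\delta/(4C_k)$ with $C_k\ge1$. Let $\varepsilon_1=K\varepsilon$, with $K$ large and $\varepsilon$ small. Assume that on $[1,T]$
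$$A\le\varepsilon^{1/2}t^{-1/2},\qquad B\le\varepsilon^{1/2},\qquad M\le\mathsf M:=\varepsilon_1t^\beta.\tag{6.1}$$
We write $f\lessapprox g$ for $f\lesssim t^{C\delta}g$, where $C$ depends only on $J$.

The *near zone* is $X\lesssim t^{1-\delta}$ and the *far zone* is $X\gtrsim t^{1-\delta}$, with arbitrary fixed constants.

**Proposition 6.1.** *Under (6.1), with constants independent of $K$,*
$$A\lesssim\varepsilon_1t^{-1/2},\qquad B\lesssim\varepsilon_1,\qquad\int_1^t\nu\lesssim\varepsilon_1(1+\log t).$$
*In the near zone, $|u|+|u_1|+|y|\lessapprox\varepsilon_1/t$.*

For bounded $t$ this follows from (5.1) and Lemma 5.3, so we take $t$ large. The same lemma gives an *interpolation principle*. Suppose $u$ or $q$ is bounded on a window by $\lambda\ge\varepsilon_1t^{-2}$, in an $L^s$ norm ($2\le s\le\infty$) with a fixed bounded weight. Then its time derivatives of order at most $J+3$ are $\lessapprox\lambda$ in that norm. Likewise, an $L^p$ bound $\lambda$ implies an $L^\infty$ bound $\lessapprox\lambda$.

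### 6.1. Consequences of scaling

Let $V=u_1-\bar uDu$, and let $Q_1\in\mathcal H_0$ have real part $-y-\frac12|u|^2$. Put $Q_2=\partial_tQ_1-\bar uV$. By (3.4), (WW) and Lemma 3.1, $DQ_1=V\in\mathcal H_1$ and $Q_2\in\mathcal H_0$. Thus $Q_1,Q_2$ are the Eulerian time derivatives of the complex potential. Define
$$G=Q_2+iu,\qquad H=2zV-itu.$$
On the surface,
$$\operatorname{Re}G=-2\operatorname{Re}(\bar uV)-\operatorname{Re}(\bar u^2Du).\tag{6.2}$$
The energies of $r$ and $r_t$ bound $W=tV+2zDu-u$ by $\mathsf M$, both in $L^2(\Gamma_t)$ and in $L^2(\Omega_t)$.

**Lemma 6.2.** $\ \|H\|+t\|G\|+t\|u\|_{L^2(\rm near)}\lesssim\mathsf M$.

*Proof.* Apply (3.4) to the scaling variation of $Q_1$. It shows that $tQ_2+2zV-2Q_1$ belongs to $\mathcal H_0$, and its real part is $r_t-\operatorname{Re}(\bar uW)$. Hence
$$\|tQ_2+2zV\|=\|tG+H\|\lesssim\mathsf M.$$
Cauchy's formula and Schur's test bound $tQ_2+2zV$ and $zV=z\partial_zQ_1$ by $\mathsf M$ in $L^2$ of the bottom. So $Q_2$ is $O(\mathsf M/t)$ there.

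Let $F=-iG$ on the surface and $F=-ie^{-i\omega}G$ on the bottom. Then $\operatorname{Im}F$ equals $-\operatorname{Re}G$ and $-Q_2\cos\omega$ respectively. Multiply $\int_{\partial\Omega_t}G^2dz=0$ by $e^{-i\omega/2}$ and take the imaginary part. This gives $\|\operatorname{Re}F\|\lesssim\|\operatorname{Im}F\|$ in $L^2(\partial\Omega_t)$. With (6.2),
$$\|H\|+t\|G\|\lesssim\mathsf M+t\|\operatorname{Re}(\bar uV)\|.$$

For $X\ge t^{3/4}$ we use the identity
$$\operatorname{Re}(\bar uV)=\operatorname{Re}\frac{\bar uH}{2z}+\frac{t|u|^2y}{2|z|^2}.\tag{6.3}$$
For $X\le t^{3/4}$ we use $t|u|\le|H|+2|zV|$. The terms in $H$ can be absorbed, and
$$\|H\|+t\|G\|\lesssim\mathsf M+t^{1/4}\|V\|_{L^2(X\le t^{3/4})}.$$

Let $n=\sup_I\|u\|_{L^2(\rm near)}$. Using $t|u|\le|H|+2|zV|$ again, and interpolating $u_1$ between $u$ and $u_k$, we get
$$n\lesssim\mathsf M/t+t^{-\delta}\big(n+n^{1-1/k}\mathsf M^{1/k}\big).$$
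Since $k\delta\ge1$, this gives $n\lesssim\mathsf M/t$. The bounds for $H$ and $G$ follow. ∎

Next, $Y=Q_1+2zu/t$ satisfies $\partial_zY=(W+3u)/t$. Thus $|\partial_zY|\lesssim\mathsf Mt^{-1}\min(d^{-1/2},d^{-1})$ at distance $d$ from the surface. At the bottom point with $|z|=t^2$ we have $|Y|\lesssim\mathsf M/t$, by (5.1) and $\|Q_1\|\lesssim\mathsf M$. Integrating from that point,
$$|y-2t^{-1}\operatorname{Re}(zu)|\lessapprox\varepsilon_1/t\qquad(X\le t^2).\tag{6.4}$$

In the far zone, let $\phi=t^2/4z$ and $\gamma=z^{1/2}e^{-i\phi}u$. By (6.4), $\operatorname{Im}\phi$ is bounded on the surface there. Moreover
$$Du=-\frac{it^2}{4z^2}u+R,\qquad R=\frac{W+u}{2z}-\frac{tH}{4z^2}.\tag{6.5}$$
So $D(e^{-i\phi}u)=e^{-i\phi}R$. Integrating the derivative of $|e^{-i\phi}u|^2$ from infinity gives
$$|\gamma|\lesssim\mathsf M(1+t/X)^{1/2}.\tag{6.6}$$

In the far zone, $e=u_1-\frac{it}{2\sigma}u$ is the sum of $\bar uDu$ and a term with $L^2$ norm $\lessapprox\varepsilon_1/t$. Its Lipschitz norm is $\lessapprox\varepsilon_1$. Averaging over intervals of length $t^{-2/3}$ gives $|e|\lessapprox\varepsilon_1t^{-2/3}$. The same argument applies to $u$ in the near zone. The interpolation principle also applies to $e$, so for $j\le J+2$,
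$$|u_j|\lessapprox\varepsilon_1t^{-2/3}\ \ \text{(near)},\qquad\Big|u_{j+1}-\frac{it}{2\sigma}u_j\Big|\lessapprox\varepsilon_1t^{-2/3}\ \ \text{(far)}.\tag{6.7}$$
The last difference is also $\lessapprox\varepsilon_1t^{-1/2}$ in $L^2(\rm far)$.

### 6.2. Integrable decay near the contact point

Define
$$\mu(t)=\varepsilon_1t^{-9/8}+t^{-1}\sup_I\|r_t/\langle\sigma\rangle\|.$$
Clearly $\mu\lesssim\mathsf M/t$.

**Lemma 6.3.** $\ \int_{t/2}^t\mu\lesssim\varepsilon_1t^{\beta-1/96}$.

*Proof.* We work in the graph coordinate. Let $\tau=t^{-1/48}$, and let $\Pi$ be the spectral projection of $\sqrt{\Lambda_0}$ on $[\tau,1/\tau]$.

The part of $\dot r$ above this range is $O(\tau\mathsf M)$ in $L^2$, since $\|\dot r\|_{\dot H^{1/2}}\lesssim\mathsf M$. The part below is $O(\tau\mathsf M)$ in $L^\infty$, since $\|f\|_\infty^2\lesssim\|f\|\|\Lambda_0f\|$. The region $X\ge1/\tau$ contributes $O(\tau\mathsf M)$ to $\|\Pi\dot r/\langle X\rangle\|$.

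For $X\le1/\tau$, let $g$ be a bump of integral one and width $\tau^6$ at $X$. Then $\Pi\dot r(X)=(\Pi\dot r,g)+O(\tau\mathsf M)$. By (5.13), $f=\Pi(\dot r+i\sqrt{\Lambda_0}\,r)$ satisfies
$$\|f_t-i\sqrt{\Lambda_0}f\|\lesssim\tau^{-2}t^{-1/2}\mathsf M.$$

Dilations conjugate $\Lambda_0$ to its multiples. Differentiating this relation shows that the spectral measure of $\sqrt{\Lambda_0}$ in the state $g$ has density at most $Cs^{-1}\|g\|(\|g\|+\|Xg_X\|)$ at $s$. For $s\ge\tau$ this is $O(\tau^{-14})$. By Plancherel's theorem,
$$\int_{\mathbb R}|(e^{is\sqrt{\Lambda_0}}f,g)|^2ds\lesssim\tau^{-14}\mathsf M^2.$$

Use Duhamel's formula on time intervals of length $t^{1/3}$. The mean of $|(f,g)|^2$ over each is $\lesssim t^{-1/3}\tau^{-14}\mathsf M^2=\tau^2\mathsf M^2$. So $\|\dot r/\langle X\rangle\|^2$ has mean $\lesssim\tau^2\mathsf M^2$. Since $\|r_{tt}\|\lesssim\mathsf M$, passing to the supremum over windows costs at most half of this gain. ∎

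**Lemma 6.4.** *For $j\le J+2$ one has $\|q_j\|_\infty\lessapprox\mu$. Moreover $|u_j|\lessapprox\langle\sigma\rangle\mu$ for $\sigma\le t^{1/2}$, and $|u_j|\lessapprox\varepsilon_1/t$ in the near zone.*

*Proof.* *Step 1: a local bound for $u$.* The formula for $r_t$ reads
$$ty_t=-r_t+2y+2\operatorname{Re}(zu_1)-t\operatorname{Re}(\bar uu_1).$$
With Lemma 6.2 and (6.4), it gives $\|y_t/\langle\sigma\rangle\|_{L^2(\rm near)}\lessapprox\mu$.

Let $c=\exp(-t^{-1/2}e^{i\omega}(z-z(t,0)))$. This function is real on the bottom and decays exponentially in the fluid, so $cu\in\mathcal H_1$. We have
$$|\operatorname{Im}(cu)|\lesssim|cy_t|+t^{-1/2}\sigma|cu|,\qquad\|\operatorname{Re}(cu)-\mathcal T_1^{-1}\operatorname{Im}(cu)\|\lesssim A\|cu\|.$$
By (3.1), $\mathcal T_1^{-1}$ is bounded on $L^2(\langle\sigma\rangle^{-2}d\sigma)$. Therefore
$$\|u/\langle\sigma\rangle\|_{L^2(\sigma\le t^{1/2})}\lessapprox\mu.\tag{6.8}$$

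*Step 2: an estimate for $q$.* On the doubled curve, $iaz_\sigma=z_{tt}+i\mathbf e$, where $\mathbf e=1$ for $\sigma>0$ and $\mathbf e=-e^{-2i\omega}$ for $\sigma<0$. By (2.1), $F=u_2+(z_{tt}+i\mathbf e)Du$ satisfies $|F|\simeq|q|$ and $\operatorname{Re}(z_\sigma F)=0$. Lemma 3.1 gives $\|q\|_p\lesssim\|(I-P)F\|_p$. By (5.7),
$$(I-P)F=2(I-P)(\bar u_1Du+\bar uDu_1)+i[\mathbf e,P]Du+\text{cubic terms},$$
and the cubic terms are $\lesssim A^2\|u\|_{W^{1,p}}\lessapprox\varepsilon_1t^{-3/2}$ in $L^p$.

By (2.1), the quadratic expression equals $i(\bar u_1u_2+\bar uu_3)$, up to cubic terms and $O(A(|q|+|q_1|))$. In the far zone its leading part cancels, by (6.7). In the near zone it is small, again by (6.7). So its $L^p$ norm is $\lessapprox\varepsilon_1t^{-7/6}$.

For the commutator, split $u=\chi_0u+(1-\chi_0)u$, where $\chi_0$ is an even cut-off at unit scale around $\sigma=0$. The kernel of $[\mathbf e,P]$ only connects points on opposite sides of $0$. One integration by parts thus bounds the second contribution by $\|u/\langle\sigma\rangle\|_p$.

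The same quantity bounds $(I-P)D(\chi_0u)=D[\chi_0,P]u$. Also $|\operatorname{Im}(z_\sigma^2Du)|\lesssim|u_2|$ by (2.1). So Lemma 3.1, in class $2$, bounds $D(\chi_0u)$. With $Z=\sup_I\|q\|_p$, interpolation in time now gives
$$Z\lessapprox\mu+AZ+\sup_I\|u/\langle\sigma\rangle\|_p.$$

*Step 3: conclusion.* By (6.6) and (6.7), the region $\sigma\ge t^{1/2}$ contributes $\lessapprox\varepsilon_1t^{-7/6}$ to the last norm. On $\sigma\le t^{1/2}$, (6.8) and (2.1) give $\|u/\langle\sigma\rangle\|_{H^1}\lessapprox\mu+Z$. The $L^p$ and $L^\infty$ norms of $u/\langle\sigma\rangle$ there are therefore $\lessapprox\mu+\sqrt{\mu Z}$.

It follows that $Z\lessapprox\mu$, and interpolation gives the first two claims. For the third, use Lemma 6.2, (2.1) and Sobolev's inequality on unit intervals. ∎

### 6.3. The amplitude along rays

**Lemma 6.5.** *For $t^{-\delta}\lesssim v\lesssim t^\delta$ there is a function $m_v(t)$ such that, with $\gamma$ evaluated on the surface at $x=vt$,*
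$$|m_v-\gamma|\lessapprox\varepsilon_1t^{-1/4},\qquad\Big|m_v'-\frac{i|m_v|^2m_v}{16v^4t}\Big|\lessapprox\varepsilon_1t^{-5/4}.$$

*Proof.* In this proof, time derivatives of holomorphic functions are Eulerian, and the surface is parametrized by $z=x+i\eta(t,x)$. For $|x-vt|\le t^{1/2}$, Lemma 6.2 and (6.4)–(6.6) give
$$\|\gamma_t\|+\|\gamma_z\|\lessapprox\varepsilon_1t^{-1/2},\quad\|G\|\lessapprox\varepsilon_1t^{-1},\quad|\gamma|\lessapprox\varepsilon_1,\quad|\eta|+|\eta_x|+|\eta_t|\lessapprox t^{-1/2}.$$
In particular $\gamma$ oscillates by $\lessapprox\varepsilon_1t^{-1/4}$ on this interval.

In the fluid, $u_{tt}+iu_z=G_z$. In terms of $\gamma$ this reads $\mathsf A_t+\mathsf B_z=\mathsf C$, where
$$\mathsf A=\gamma-\frac{iz}t\gamma_t,\qquad\mathsf B=\frac zt\gamma+\frac itz^{3/2}e^{-i\phi}G,\qquad\mathsf C=\frac\gamma t+\frac{iz}{t^2}\gamma_t+\frac it\partial_z(z^{3/2}e^{-i\phi})G.$$
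On the surface it follows that $\partial_t(\mathsf Az_x)+\partial_x(\mathsf B-\mathsf Az_t)=\mathsf Cz_x$ in the sense of distributions.

Let $\psi(t,x)$ be a fixed bump function of $(x-vt)/t^{1/2}$, normalized so that $\int\psi z_xdx=1$. Put $m_v=\int\psi\mathsf Az_xdx$. The first claim is then clear.

In $m_v'$, the function $\gamma$ is integrated against $\partial_t(\psi z_x)+\partial_x(\psi(z/t-z_t))$. This has integral zero and $L^1$ norm $\lessapprox1/t$, so its contribution is $\lessapprox\varepsilon_1t^{-5/4}$. Since $\|\psi_t\|+\|\psi_x\|\lessapprox t^{-3/4}$, the Cauchy–Schwarz inequality gives the same bound for all other terms but one. Up to such errors,
$$m_v'=-\frac t{4\sqrt{vt}}\int\psi e^{-it^2/4x}G\,dx.$$

The function $e^{i\phi}G$ is holomorphic and decays exponentially below the surface. Stokes' formula on a box of depth $t^{1/2}$ gives $|\int\psi e^{i\phi}G\,dz|\lessapprox\varepsilon_1t^{-7/4}$. We may therefore replace $G$ by $G+\bar G$.

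Now use (6.2). By (6.3), its quadratic term is $\lessapprox\varepsilon_1t^{-3/2}$ in $L^2$ on our interval, which is admissible. By (6.5), the cubic term of $2\operatorname{Re}G$ is $\frac i{4v^2}|u|^2(\bar u-u)$, up to admissible errors. Substitute $u=(vt)^{-1/2}e^{it^2/4x}m_v$. The term with $\bar u$ oscillates and is removed by one integration by parts. The other term gives the stated coefficient. ∎

*Proof of Proposition 6.1.* By Lemma 6.5, $\big||m_v|'\big|\lesssim\varepsilon_1t^{-6/5}$. Let $t_0$ be a large fixed time. We integrate from $t_v=\max(t_0,v^{1/\delta},v^{-1/\delta})$, when the ray enters the range of that lemma.

If $v\le1$, the ray lies in the near zone at time $t_v$. Lemma 6.4 then gives $|\gamma|\lesssim\varepsilon_1t_v^{-1/5}\lesssim\varepsilon_1v^{J+4}$ along the ray.

If $v\ge1$, (6.6) gives $|\gamma|\lesssim\varepsilon_1t_v^\beta\lesssim\varepsilon_1v^{1/4}$. The same bound follows directly from (6.6) when $v\ge t^\delta$.

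Combining these bounds with (6.7), we have in the far zone
$$|u_j|\lesssim\varepsilon_1t^{-1/2}\min(X/t,1)+\varepsilon_1t^{-3/5}\qquad(j\le J+2).\tag{6.9}$$
Lemma 6.4 covers the near zone, and (2.1) gives the space derivatives. This proves the bound for $A$. The near-zone bounds follow from Lemma 6.4 and (6.4).

For $j\ge1$, the $L^2$ norm of $u_j$ on $X\le t$ is $\lesssim\varepsilon_1$ by the pointwise bounds. On $X\ge t$, use also the $L^2$ form of (6.7). Finally $\|u\|\lesssim\|y_t\|\lesssim\sup_I(\|y\|+\|y_{tt}\|)$. So $B\lesssim\varepsilon_1$.

To bound $\nu$, use (6.9) in the far zone and Lemma 6.4 in the near zone. For $\sigma\le t^{1/2}$, take the geometric mean of the two bounds on $u_j$. This gives
$$\nu\lesssim\varepsilon_1/t+t^{C\delta}\big(\mu+\sqrt{\varepsilon_1\mu/t}\,\big).$$
For small $\delta$, the last term has integral $O(\varepsilon_1)$ by Lemma 6.3. ∎

## 7. Proof of the main results

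*Proof of Theorem 1.1.* Take $\delta$ small in terms of $\kappa$, and $N\ge\max(k+3,N(J+3))$. Proposition 4.1 gives a solution on $[0,1]$ with $A(1)$ and $B(1)$ small. By (5.11) and Lemma 5.3, $A(1)+B(1)+M(1)\lesssim\varepsilon$.

Let $T^*$ be the supremum of the times $T$ such that the solution exists on $[0,T]$ and (6.1) holds on $[1,T]$. Propositions 5.1 and 6.1 and Gronwall's lemma give, for $t<T^*$,
$$M\le C\varepsilon(et)^{CK\varepsilon},\qquad A\le CK\varepsilon t^{-1/2},\qquad B\le CK\varepsilon,$$
with $C$ independent of $K$. For $K=4C$ and small $\varepsilon$, these bounds strictly improve (6.1).

At any time $t\in[1,T^*)$, pass to graph labels and translate horizontally, so that $w=iy$. This preserves the class of solutions. By (5.1) and Lemma 5.3, the time derivatives of $w$ up to order $N(2)$ are $O(K\varepsilon)$ in $Y_1$. Proposition 4.1 extends the solution uniquely to time $t+1$. By continuity, $T^*=\infty$. Negative times follow by time reversal.

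Since $\eta_x=-x_{tt}/(1+y_{tt})$ and $|z(t,0)|=|y(t,0)|/\sin\omega$, the stated estimates follow from Proposition 6.1 and the maximum principle. ∎

*Proof of Theorem 1.2.* By Lemma 6.5, $|m_v|$ converges at the rate $t^{-1/4+C\delta}$. Call its limit $c_v$. Then $m_v\exp(-ic_v^2\log t/16v^4)$ converges at the same rate, and we define $\gamma_\infty(v)$ as its limit. Since $u=z^{-1/2}e^{i\phi}\gamma$ and $|\eta|\lessapprox\varepsilon t^{-1/2}$ on the ray, the expansion follows. ∎

*Proof of Corollary 1.3.* Proposition 4.1 gives a solution on $[0,1]$, whose state at $t=1$ is compatible. We can take $c_0=1$ in its proof, so this state is small in $Y_1^S$ up to order $N$.

The potential $\psi=\int_0^1(\frac12|u|^2-y-\lambda p)\,dt$ is also small in $Y_1^S$. Apply (3.4) to its extension in $\mathcal H_0$, with the variation given by dilation about the contact point. This shows that $(z-z(1,0))u$ belongs to $\mathcal H_0$ and is small in $H^1$. Hence $u$ and $z\partial_zu$ are small in $L^2(\Omega_1)$. ∎

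## Appendix: Some known results

Write $\Delta f=f(\sigma)-f(\sigma')$, and let $z$ be a bi-Lipschitz parametrization of a Lipschitz graph.

**Theorem A.1** ([CMM, CJ]; see also [W]). *Let $1<p<\infty$, $1<p_i\le\infty$ and $1/p=\sum_{i=0}^n1/p_i$. Then*
$$\Big\|\,\mathrm{p.v.}\int\frac{\Delta A_1\cdots\Delta A_n}{(\Delta z)^{n+1}}f(\sigma')\,d\sigma'\Big\|_p\lesssim\|f\|_{p_0}\prod_{i=1}^n\|A_i'\|_{p_i}.$$
*The projection $P$ is bounded on $L^p$ and, by Privalov's theorem, on $L^2\cap C^\alpha$.*

These bounds are uniform under small complex perturbations of $z_\sigma$ in $L^\infty$, which gives the analytic dependence of $P$.

We apply the theorem to
$$\widetilde{\mathcal C}(A_1,\dots,A_n;f)=\int\frac{\Delta A_1\cdots\Delta A_n}{(\Delta z)^n}f_\sigma(\sigma')\,d\sigma'.$$
It obeys the same product bound with all arguments but one differentiated. To leave $f$ undifferentiated, integrate by parts. To leave $A_1$ undifferentiated, split $\Delta A_1$ into two terms; this requires one of the other exponents to be finite. The derivative $\partial_\sigma\widetilde{\mathcal C}$ obeys the bound with all arguments differentiated.

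**Theorem A.2** (Nash–Moser iteration with an approximate inverse; [Z], [H, III.3.3]). *Consider smooth Banach-space-valued functions on $[0,1]$ vanishing to infinite order at $0$, with the norms of $C^s$. Let $\mathcal F$ be defined for $\|f\|_{C^{s_0}}\le\rho$, and suppose*
$$\mathcal F'(f)\mathcal V(f)g=g+\mathcal B(f)(\mathcal F(f),g),$$
*with $\mathcal V(f)$ linear and $\mathcal B(f)$ bilinear. Assume that $\mathcal F,\mathcal F',\mathcal F'',\mathcal V,\mathcal B$ satisfy tame estimates with a fixed loss. There is $s_1$, depending only on $s_0$ and the loss, with the following property. If $\|\mathcal F(0)\|_{C^{s_1}}$ is small in terms of $\rho$ and the constants of order at most $s_1$, then $\mathcal F$ has a smooth zero in this ball.*

The iteration is $f_{n+1}=f_n-S_n\mathcal V(f_n)\mathcal F(f_n)$. In our setting, the smoothing operators $S_n$ are time convolutions with Schwartz kernels supported in $t\ge0$ whose higher moments vanish.
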